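\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newenvironment{pf}{\par\medskip\noindent{\em Proof. }}{\hfill $\square$\par\medskip}
\newenvironment{pfof}[1]{\par\medskip\noindent{\em Proof of #1. }}{\hfill $\square$\par\medskip}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Conj}{\operatorname{Conj}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}

\title{Separability of conjugacy classes by traces in free groups and hyperbolic $3$-manifold groups}
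\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma$ be the fundamental group of an orientable hyperbolic $3$-manifold of finite volume, a right-angled Artin group, or a cocompactly cubulated hyperbolic group. We construct a single representation $\Gamma\to\SL_d(\C)$ in which two elements have the same trace only if they are conjugate in $\Gamma$. For free groups one can take $d=12$. This settles a problem of Lawton, Louder and McReynolds. Reducing modulo primes, we deduce that non-conjugate elements of length at most $n$ remain non-conjugate in a finite quotient of $\Gamma$ whose order is bounded by a polynomial in $n$.
\end{abstract}

\section{Introduction}

The character of a representation $\rho$ of a group $\Gamma$ is the function $g\mapsto\tr\rho(g)$. Characters are the most readily computed functions on the set of conjugacy classes of $\Gamma$. For the fundamental group of a closed hyperbolic manifold, the non-trivial conjugacy classes are the oriented closed geodesics, and one would like to know how much of a geodesic a character can remember.

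\begin{definition}
Let $\Gamma$ be a finitely generated group with a word metric. A representation $\rho:\Gamma\to\SL_d(\C)$ is \emph{separating} if $\tr\rho(g)\neq\tr\rho(h)$ whenever $g$ and $h$ are not conjugate in $\Gamma$.
\begin{enumerate}
\item Two elements of $\Gamma$ are \emph{$\SL_d$-trace equivalent} if they have the same trace in every representation $\Gamma\to\SL_d(\C)$.
\item The group $\Gamma$ is \emph{conjugacy separable} if any two non-conjugate elements have non-conjugate images in some finite quotient.
\item For such a group, $\Conj_\Gamma(n)$ is the least number such that, for each non-conjugate pair of elements of length at most $n$, this happens in a quotient of order at most $\Conj_\Gamma(n)$.
\end{enumerate}
\end{definition}

A separating representation is faithful. If one exists in dimension $d$, then $\SL_d$-trace equivalence is the same as conjugacy, and $\Gamma$ is conjugacy separable.

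Horowitz \cite{Ho} found arbitrarily large sets of pairwise non-conjugate, $\SL_2$-trace equivalent elements in the free group of rank two, and Randol \cite{Ra} deduced that the length spectrum of a hyperbolic surface always has unbounded multiplicity. In the other direction, Lawton, Louder and McReynolds \cite{LLM}, following work of Wehrfritz \cite{We}, showed that each element $g$ of a free group or a surface group is distinguished from all other conjugacy classes by some character, whose dimension depends on $g$. They left open whether these groups have a separating representation, which is their property (A). For free groups this asks whether there is any dimension in which Horowitz's phenomenon disappears. Here we answer this question, and draw the consequences for $\Conj_\Gamma$.

\subsection{Separating representations}

We begin with free groups, for which the dimension is explicit.

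\begin{theorem}\label{t:free}
In a finitely generated free group $F$, any two $\SL_{12}$-trace equivalent elements are conjugate. Moreover, $F$ has a separating representation in $\SL_{12}(\C)$.
\end{theorem}

Adding trivial summands gives the same statement for every $d\geq 12$. We do not decide the cases $3\leq d\leq 11$.

The main theorem covers a much larger class of groups. We call a group \emph{special} if it is the fundamental group of a compact, non-positively curved, $A$-special cube complex in the sense of Haglund and Wise \cite{HW}. A group has \emph{unique roots} if $g^e=h^e$ with $e\geq 1$ implies $g=h$.

\begin{theorem}\label{t:special}
Let $\Gamma$ be a virtually special group. If $\Gamma$ has unique roots, or if $\Gamma$ is word-hyperbolic, then $\Gamma$ has a separating representation.
\end{theorem}

This applies to all special groups, and so to right-angled Artin groups. By Agol's theorem \cite{Ag} it also applies to every word-hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex. The simplest examples are the fundamental groups of closed hyperbolic surfaces. The work of Agol and Wise \cite{Ag,Wi} also yields the following case.

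\begin{theorem}\label{t:3mfd}
If $M$ is an orientable hyperbolic $3$-manifold of finite volume, then $\pi_1(M)$ has a separating representation.
\end{theorem}

Some geometric hypothesis is needed. All compact $3$-manifold groups are now known to be linear \cite{Wi2,WY}, but consider a generator $z$ of the centre of the integral Heisenberg group. In any representation, $z$ acts as a commutator on each of its generalized eigenspaces, so its eigenvalues are roots of unity. Infinitely many of its powers therefore share a trace, although no two of them are conjugate.

\subsection{Effective conjugacy separability}

Minasyan proved that special groups are conjugacy separable \cite{Mi}. Minasyan and Zalesskii did the same for virtually special hyperbolic groups \cite{MZ}, and Hamilton, Wilton and Zalesskii for the fundamental groups of compact orientable $3$-manifolds \cite{HWZ}. Much less is known about the size of the quotients required. For free groups and surface groups, \cite{LLM} gives a polynomial bound when one of the two elements is held fixed, but the resulting bound on $\Conj_\Gamma(n)$ is superexponential; see \cite{DFP} for a survey. To our knowledge, no polynomial bound was available for any non-abelian free group.

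\begin{theorem}\label{t:effective}
Let $\Gamma$ be a group as in Theorem \ref{t:free}, \ref{t:special} or \ref{t:3mfd}. There are constants $d$ and $C$ with the following property. If $g,h\in\Gamma$ are non-conjugate and have length at most $n$, then they have different traces under some homomorphism $\Gamma\to\SL_d(\F_q)$ with $q\leq Cn$. In particular,
\[
\Conj_\Gamma(n)=O(n^{d^2-1}).
\]
For free groups, $\Conj_\Gamma(n)=O(n^{143})$.
\end{theorem}

Part of the proof resembles the argument of \cite{HWZ}. There, double cosets in a Kleinian group are recognized from matrix entries, which are then reduced modulo suitable primes. When the given representation does not suffice, it is changed by Dehn filling. Conjugacy separability is then derived from double-coset separability. We also pass from double cosets to conjugacy classes, but we make this passage with the matrix entries themselves, and reduce modulo a prime only at the very end. We construct one matrix entry that determines a double coset, and evaluate it at each of the places where a cyclic word can be cut open. A trace can only record a sum over these places. However, traces in a bounded dimension record all correlations of order at most six in the resulting periodic sequence. By a theorem from crystallography, due to Gr\"unbaum and Moore \cite{GM}, these determine the sequence up to rotation.

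\subsection{An outline}

Section \ref{s:algebra} contains the theorem on correlations and some generalities about representations over polynomial rings. Theorem \ref{t:free} is proved in Section \ref{s:free}. Section \ref{s:words} treats cyclic words in partially commuting letters. In Section \ref{s:special} we transfer this result to right-angled Coxeter groups and prove Theorems \ref{t:special}, \ref{t:3mfd} and \ref{t:effective}.

\section{Algebraic preliminaries}\label{s:algebra}

This section collects the algebraic facts on which the later arguments rest.

\begin{notation}
All groups are finitely generated. We write $E_{ij}$ for the matrix units, and $R$ for the polynomial ring over $\overline{\Q}$ in countably many variables. The variables are given whatever names are convenient, and different names denote different variables. A \emph{correlation of order $k$} of a function $c:\Z/n\to R$ is a sum
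\[
\sum_{i\in\Z/n}c(i+d_1)\cdots c(i+d_k),\qquad d_1,\ldots,d_k\in\Z/n.
\]
\end{notation}

\begin{lemma}\label{l:generators}
Let $A$ be a finite cyclic group. Every element of $2A$ is a sum of two generators of $A$, and every other element is a sum of three generators.
\end{lemma}

\begin{pf}
For the first claim, the Chinese Remainder Theorem lets us assume that $A=\Z/p^j$. If $p$ is odd, write $x=u+(x-u)$ with $u\not\equiv 0,x \pmod p$. If $p=2$, then $x$ is even and $x=1+(x-1)$. For the second claim, subtract a generator to obtain an element of $2A$.
\end{pf}

The next theorem is due to Gr\"unbaum and Moore \cite{GM}; see also Pebody \cite{Pe}, and \cite{NR} for related uses of correlations in reconstructing circular strings. Since everything depends on it, we give a proof.

\begin{theorem}\label{t:six}
Let $c,c':\Z/n\to R$ take values in polynomials with integer coefficients. If their corresponding correlations of order at most $6$ are equal, then there is an integer $m$ such that $c'(i)=c(i-m)$ for all $i$.
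\end{theorem}

\begin{pf}
Specialize the variables to integers in such a way that distinct values of $c$ and $c'$ remain distinct. We may thus assume that $c$ and $c'$ take values in $\Z$.

Let $\zeta$ be a primitive $n$-th root of unity and put $\hat c(a)=\sum_i c(i)\zeta^{ai}$ for $a\in\Z/n$. If $a_1+\cdots+a_k=0$, then
\[
\prod_{j=1}^k\hat c(a_j)=\frac1n\sum_{d_1,\ldots,d_k}\zeta^{a_1d_1+\cdots+a_kd_k}\sum_i\prod_{j=1}^k c(i+d_j).
\]
For $k\leq 6$ this product is therefore the same for $c$ and $c'$. Taking $k=2$ shows that $|\hat c|=|\hat c'|$, so $\hat c$ and $\hat c'$ have the same support $Y$. If $u$ is a unit modulo $n$, then $\hat c(ua)$ is a Galois conjugate of $\hat c(a)$. Hence, for $a\in Y$, every generator of $\langle a\rangle$ lies in $Y$.

Define $r=\hat c'/\hat c$ on $Y$. Then $r(-a)=r(a)^{-1}$, and for elements of $Y$ we have
\begin{equation}\label{e:ratio}
\sum_{j=1}^p a_j=\sum_{j=1}^q b_j,\quad p+q\leq 6\qquad\Longrightarrow\qquad\prod_{j=1}^p r(a_j)=\prod_{j=1}^q r(b_j).
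\end{equation}
Let $A=\langle a\rangle$ with $a\in Y$. Write $x\in A$ as a sum of one, two or three generators $u_j$ of $A$, and put $\chi_A(x)=\prod_j r(u_j)$. By Lemma \ref{l:generators} and (\ref{e:ratio}), this is well defined. At least one of $x$ and $x+a$ lies in $2A$, so these two elements can be written using at most five generators in total. By (\ref{e:ratio}) again, $\chi_A(x+a)=\chi_A(x)r(a)$. It follows that $\chi_A$ is a character of $A$, so $\chi_A(x)=\zeta^{m_Ax}$ for an integer $m_A$ that is well defined modulo $|A|$.

If $A$ and $B$ are two such subgroups, then (\ref{e:ratio}) shows that $\chi_A=\chi_B$ on $A\cap B$. That is, $m_A\equiv m_B$ modulo $\gcd(|A|,|B|)$. By the Chinese Remainder Theorem there is an integer $m$ with $m\equiv m_A\pmod{|A|}$ for every $A$. Then $\hat c'(a)=\zeta^{ma}\hat c(a)$ for all $a$, and Fourier inversion gives the result.
\end{pf}

The representations that we construct depend polynomially on parameters.

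\begin{definition}
A \emph{family} for a group $\Gamma$ is a homomorphism $\Gamma\to\GL_d(R)$ whose image becomes finite when all the variables are set to zero. Let $\X(\Gamma)$ be the $\overline{\Q}$-linear span of the characters of families. We call $\Gamma$ \emph{trace separable} if there is a finite subset of $\X(\Gamma)$ such that any two elements on which all its members agree are conjugate.
\end{definition}

Tensor products, exterior powers, pull-backs, and inductions from subgroups of finite index all take families to families. So $\X$ is closed under products, pull-back and induction. By Newton's identities, $\tr\rho(g^e)$ is a polynomial in the traces of the exterior powers of $\rho(g)$. Hence if $\chi\in\X(\Gamma)$ and $e\geq1$, then the function $g\mapsto\chi(g^e)$ also lies in $\X(\Gamma)$.

\begin{lemma}\label{l:single}
If $\Gamma$ is trace separable, then there is a family $\Gamma\to\SL_d(R)$ whose character is injective on conjugacy classes.
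\end{lemma}

\begin{pf}
There are families $\rho_1,\ldots,\rho_m$ whose characters jointly distinguish all conjugacy classes. Rename the variables so that no two of these families share a variable. For $g,h\in\Gamma$, put $\delta_j=\tr\rho_j(g)-\tr\rho_j(h)$. The vector of constant terms $(\delta_j(0))_j$ takes only finitely many values as $g$ and $h$ vary. Choose positive integers $n_j$ such that $\sum_j n_j\delta_j(0)\neq0$ whenever this vector is non-zero.

Each $\det\rho_j(g)$ is a unit of $R$, hence a constant, so $\det\rho_j$ has finite image. After multiplying all the $n_j$ by a common factor, we may therefore assume that $\rho=\bigoplus_j\rho_j^{\oplus n_j}$ has determinant one. Suppose that $\tr\rho(g)=\tr\rho(h)$, so that $\sum_j n_j\delta_j=0$. Since the variables are disjoint, each $\delta_j$ is constant. By the choice of the $n_j$, each $\delta_j$ is zero, and so $g$ is conjugate to $h$.
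\end{pf}

The last result of this section carries out the reduction modulo primes. That a separating representation leads to a polynomial bound on $\Conj_\Gamma$ was observed in \cite{LLM}.

\begin{proposition}\label{p:reduce}
Suppose that the character of $\rho:\Gamma\to\SL_d(R)$ is injective on conjugacy classes. Then $\Gamma$ has a separating representation in $\SL_d(\C)$, and the conclusion of Theorem \ref{t:effective} holds for $\Gamma$ with this value of $d$.
\end{proposition}

\begin{pf}
For the first claim, send the variables to algebraically independent complex numbers.

For the second, fix a finite symmetric generating set. There are a ring of integers $\mathcal O$ in a number field, a positive integer $b$ and variables $y_1,\ldots,y_m$ such that $b\rho(s)$ has entries in $\mathcal O[y_1,\ldots,y_m]$ for every generator $s$. Let $g$ and $h$ be non-conjugate elements of length at most $n$. Then
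\[
\delta=b^n\big(\tr\rho(g)-\tr\rho(h)\big)
\]
is a non-zero polynomial over $\mathcal O$ of degree at most $C_1n$. Its coefficients have absolute value at most $e^{C_2n}$ in every complex embedding, so a non-zero coefficient $\alpha$ has norm at most $e^{C_3n}$ in absolute value. Here the $C_i$ depend only on $\rho$ and the generating set.

By Landau's prime ideal theorem, for all large $x$ the product of the norms of the prime ideals with norm in $(x,2x]$ exceeds $e^{x/2}$. Take $x=C_4n$ with $C_4$ sufficiently large. We obtain a prime ideal that divides neither $\alpha$ nor $b$, and whose norm $q$ satisfies $C_1n<q\leq 2C_4n$. The reduction of $\delta$ is a non-zero polynomial over $\F_q$ of degree less than $q$, so it is non-zero at some point of $\F_q^m$. Reducing $\rho$ and evaluating at this point gives the required homomorphism. Finally, $|\SL_d(\F_q)|\leq q^{d^2-1}$.
\end{pf}

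\section{Proof of trace separability for free groups}\label{s:free}

The proof of Theorem \ref{t:free} has two parts. First we show that traces of $6\times6$ matrices determine a cyclic word. Then we recover these traces as leading coefficients of characters of the free group. The use of leading coefficients to detect reduced words is a classical device in proofs of linearity; see Shalen \cite{Sh} and, for recent developments, \cite{DT}.

\begin{lemma}\label{l:monoid}
Let $w$ and $w'$ be words of the same length $\ell\geq1$ in a finite alphabet $S$. Suppose that $\tr\theta(w)=\tr\theta(w')$ for every assignment of complex $6\times6$ matrices $\theta(s)$ to the letters, extended multiplicatively to words. Then $w'$ is a cyclic permutation of $w$.
\end{lemma}

\begin{pf}
Padding with zeros, we have the same hypothesis for $k\times k$ matrices with $k\leq6$. Write $w=s_1\cdots s_\ell$, with indices modulo $\ell$, and fix an injection $c:S\to\Z$. For positive integers $e_1,\ldots,e_k$, put
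\[
\theta(s)=\diag(x_1,\ldots,x_k)+\sum_{j\in\Z/k}\varepsilon_j\,c(s)^{e_j}E_{j,j+1}.
\]
Expand $\tr\theta(w)$ as a sum over closed walks of length $\ell$ in $\Z/k$. The coefficient of $\varepsilon_1\cdots\varepsilon_k$ comes from the walks that use each of the terms $E_{j,j+1}$ exactly once. If $E_{j,j+1}$ is used at position $i+d_j$, where $d_1=0$, we find that this coefficient is
\[
\sum_{0=d_1<\cdots<d_k<\ell}\Big(\sum_{i\in\Z/\ell}\prod_{j=1}^k c(s_{i+d_j})^{e_j}\Big)\prod_{j=1}^k x_{j+1}^{\,d_{j+1}-d_j-1},
\]
where $d_{k+1}=\ell$ and $x_{k+1}=x_1$. Different tuples $(d_j)$ give different monomials, so each inner sum is the same for $w$ and $w'$. After collecting repeated offsets and translating, every correlation of order at most $6$ of the function $i\mapsto c(s_i)$ is one of these inner sums. Theorem \ref{t:six} now applies.
\end{pf}

\begin{pfof}{Theorem \ref{t:free}}
Let $B$ be a basis of $F$ and let $S=B\cup B^{-1}$. Suppose that $g$ and $h$ are $\SL_{12}$-trace equivalent, and represent their conjugacy classes by cyclically reduced words $w$ and $w'$.

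Send one element of $B$ to $\diag(t,t,t^{-2},1,\ldots,1)$ and the others to the identity. An element with exponent sum $e$ then has trace $2t^e+t^{-2e}+9$, and this function of $t$ determines $e$. So $g$ and $h$ have the same image in the abelianization of $F$. Every representation $F\to\GL_{12}(\C)$ is the product of a scalar representation and a representation in $\SL_{12}(\C)$. Hence $g$ and $h$ have the same trace in every representation $F\to\GL_{12}(\C)$.

Choose distinct lines $L_s\subset\C^2$ for $s\in S$, and let $P_s$ be the projection onto $L_s$ with kernel $L_{s^{-1}}$. Then $P_s+P_{s^{-1}}=I$, and $P_sP_{s'}=0$ only if $s'=s^{-1}$. Because the $P_s$ have rank one, it follows that
\[
\kappa(u)=\tr(P_{s_1}\cdots P_{s_\ell})\neq0
\]
for every cyclically reduced word $u=s_1\cdots s_\ell$.

Now choose arbitrary matrices $\theta(s)\in\GL_6(\C)$ for $s\in S$, with no relation imposed between $\theta(s)$ and $\theta(s^{-1})$. For $t\in\C^\times$, put
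\[
\rho_t(s)=t\,\theta(s)\otimes P_s+t^{-1}\theta(s^{-1})^{-1}\otimes P_{s^{-1}}.
\]
Then $\rho_t(s)\rho_t(s^{-1})=I$, so $\rho_t$ is a representation $F\to\GL_{12}(\C)$. For $u$ as above, $\tr\rho_t(u)$ is a Laurent polynomial in $t$ of degree at most $\ell$, and the coefficient of $t^\ell$ is $\kappa(u)\tr\theta(u)$.

Taking every $\theta(s)=I$, we see that $w$ and $w'$ have the same length and that $\kappa(w)=\kappa(w')$. Therefore $\tr\theta(w)=\tr\theta(w')$ for all choices of invertible matrices, and by continuity for all choices of matrices. Either both words are empty or Lemma \ref{l:monoid} applies. In both cases $g$ is conjugate to $h$.

By Gaussian elimination, there is a finite sequence of pairs $(i,j)$ with $i\neq j$ such that every element of $\SL_{12}(\C)$ is a product of matrices $I+yE_{ij}$ following this sequence. Send each element of $B$ to such a product, using a new variable for every factor. This gives a family $F\to\SL_{12}(R)$ that specializes to every representation in $\SL_{12}(\C)$. Its character is therefore injective on conjugacy classes, and Proposition \ref{p:reduce} completes the proof.
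\end{pfof}

\section{Double cosets and cyclic words}\label{s:words}

We now extend Lemma \ref{l:monoid} to alphabets in which some letters commute. A word no longer has a well-defined sequence of letters, and we replace that sequence by a sequence of double cosets.

\begin{notation}
Let $S$ be the vertex set of a finite simple graph. Put $m=|S|$ and $N=2m+2$. Two letters \emph{commute} if they are adjacent. Let $D(s)$ be the set of letters that are not adjacent to $s$; note that $s\in D(s)$.

A \emph{swap} interchanges two consecutive commuting letters of a word, and a \emph{rotation} moves the first letter to the end. We write $u\equiv u'$ if $u$ and $u'$ are related by swaps. Two words are \emph{cyclically equivalent} if they are related by swaps and rotations.

A \emph{representation of $S$} assigns square matrices $\theta(s)$ over $R$ to the letters, so that commuting letters receive commuting matrices. We extend $\theta$ multiplicatively to words.

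The positions of a word with letters $s_p$ carry a strict partial order $\prec$, generated by the relations $p\prec q$ for $p<q$ and $s_p\in D(s_q)$. Swaps preserve this order. A \emph{subword} is formed from any set of positions, not necessarily consecutive.
\end{notation}

Fix a letter $a$, and let $L=S-D(a)$ be the set of letters that commute with it. For a word $u$, let $u^\circ$ be the subword on the positions of $aua$ that lie strictly between the first position and the last in the order $\prec$. Multiplying $u$ on either side by letters of $L$ does not change $u^\circ$. We think of $u^\circ$ as the shortest representative of a double coset of $L$. The next proposition detects it by a single matrix entry.

\begin{proposition}\label{p:double}
There are a representation $\mu$ of $S$, a row vector $\lambda$ and a column vector $v$, whose entries are polynomials with integer coefficients, with the following properties.
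\begin{enumerate}
\item For each $r\in L$, we have $\lambda\mu(r)=\lambda$ and $\mu(r)v=v$.
\item If $\lambda\mu(u)v=\lambda\mu(u')v$, then $u^\circ\equiv u'^\circ$.
\end{enumerate}
\end{proposition}

\begin{pf}
We first construct a matrix entry that determines a word up to swaps. For $s\in S$ and $t\in D(s)$, let $f_{s,t}(u)$ be the integer whose base $3$ expansion is obtained from $u$ by writing $1$ for each $s$, writing $2$ for each $t$ if $t\neq s$, and deleting all other letters. Represent a letter with digit $\delta$ by $\left(\begin{smallmatrix}1&\delta\\0&3\end{smallmatrix}\right)$, and all other letters by $I$. This is a representation of $S$ whose upper right entry is $f_{s,t}$. Taking a direct sum, we can write
\[
f(u)=\sum_{s\in S}\sum_{t\in D(s)}y_{s,t}f_{s,t}(u)
\]
in the form $\lambda_0\mu_0(u)v_0$.

Suppose that $f(u)=f(u')$. Then $u$ and $u'$ have the same subword in the letters $\{s,t\}$, for all $s$ and all $t\in D(s)$. If $s$ is the first letter of $u$, it follows that no letter of $D(s)$ precedes the first $s$ in $u'$. So this $s$ can be swapped to the front of $u'$. Cancelling it and using induction, we obtain $u\equiv u'$.

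Let $u^+$ be the subword of $u$ on the positions that lie above the first position of $au$. Given any triple $(\lambda,\mu,v)$, we form a new triple of block matrices, with blocks indexed by the subsets $T\subseteq S$:
\[
\mu'(s)=\sum_{T\not\ni s}I\otimes E_{T,T}+\sum_{T\ni s}\mu(s)\otimes E_{T,\,T\cup D(s)}.
\]
The row $\lambda'$ has the block $\lambda$ at $T=D(a)$ and zeros elsewhere. The column $v'$ has the block $v$ at every $T$. If $r$ and $s$ commute, then adding $D(r)$ to $T$ does not affect whether $s\in T$, and vice versa. Hence $\mu'$ is a representation of $S$.

As $\lambda'$ is multiplied by the successive letters of $u$, its block moves to the index $T$ that is the union of $D(a)$ and the sets $D(s)$ for the letters $s$ of $u^+$ read so far. The next position belongs to $u^+$ exactly when its letter lies in $T$. Therefore
\[
\lambda'\mu'(u)v'=\lambda\mu(u^+)v.
\]
For $r\in L$ we have $\lambda'\mu'(r)=\lambda'$, since $r\notin D(a)$. Moreover, if $\mu(r)v=v$, then $\mu'(r)v'=v'$.

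Let $u^-$ be the subword of $u$ on the positions that lie below the last position of $ua$. Apply the transpose of the construction above to $(\lambda_0,\mu_0,v_0)$. This gives a triple that computes $f(u^-)$, and whose column vector is fixed by $L$. Now apply the construction itself to this triple. The result satisfies (1) and computes $f((u^+)^-)$. A chain that starts at a position of $u^+$ stays above the initial $a$, so $(u^+)^-=u^\circ$. This proves (2).
\end{pf}

Let $w$ be a word containing $a$. Form the graph whose vertices are the letters occurring in $w$, with distinct letters joined when they do not commute. Let $w_a$ be the subword of $w$ consisting of the letters in the component of $a$. We show that the double coset of a high power of $w$ remembers $w_a$.

\begin{lemma}\label{l:recover}
Let $w$ and $w'$ be words that begin with $a$, and in which each letter occurs equally often. Write $w^N=au$ and $w'^N=au'$. If $u^\circ\equiv u'^\circ$, then $w_a$ and $w'_a$ are cyclically equivalent.
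\end{lemma}

\begin{pf}
Deleting the letters outside the component of $a$ does not change $u^\circ$ or $u'^\circ$, so we may assume that $w=w_a$ and $w'=w'_a$. Let $\ell$ be the length of $w$, and let $n$ be the number of occurrences of $a$ in $w$. Consider the bi-infinite word $\cdots www\cdots$, with positions indexed by $\Z$ and a copy of $w$ starting at $0$.

If $q-p\geq m\ell$, then $p\prec q$. Indeed, $s_p$ is joined to $s_q$ by a path of at most $m-1$ steps between non-commuting letters. Each step can be realized by moving at most $\ell$ places to the right. We arrive at an occurrence of the letter $s_q$ to the left of $q$.

Put $J_0=\{p\mid p\preceq 2m\ell\}$. For $J\subseteq\Z$, write $\Delta(J)=(J+\ell)-J$ for the set of positions that lie in the translate $J+\ell$ but not in $J$. Let $z$ be the subword on $\Delta(J_0)$. Every $p\in\Delta(J_0)$ satisfies $p>m\ell$ and $p\preceq(2m+1)\ell$, so $0\prec p\prec N\ell$. Thus $z$ is a subword of $u^\circ$.

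A chain between two positions of $u^\circ$ stays in $u^\circ$. So $z$ can be described within $u^\circ$: it consists of the positions that are below or equal to the $(2m+1)n$-th occurrence of $a$, but are neither below nor equal to the $2mn$-th occurrence. Up to swaps, $z$ therefore depends only on $n$ and the class of $u^\circ$ under $\equiv$. It remains to show that $z$ is cyclically equivalent to $w$, since the same argument then applies to $w'$.

Start with $J=\{p\mid p\leq 2m\ell\}$. This set is closed downwards for $\prec$, and the subword on $\Delta(J)$ is a cyclic permutation of $w$. Remove the finitely many elements of $J$ that are not in $J_0$, one at a time, from right to left. Each element $p$ is $\prec$-maximal in the current set $J$ when it is removed, so the new set $J'$ is again closed downwards. Since $p-\ell\prec p\prec p+\ell$, the set $\Delta(J')$ is obtained from $\Delta(J)$ by deleting $p+\ell$ and adding $p$. The position $p+\ell$ is maximal in $\Delta(J)$, and $p$ is minimal in $\Delta(J')$. Up to swaps, the two subwords are therefore $z_0s_p$ and $s_pz_0$ for some word $z_0$. So each removal preserves the cyclic equivalence class, as required.
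\end{pf}

\begin{theorem}\label{t:words}
There is a finite set $\Theta$ of representations of $S$ with the following property. If $\tr\theta(w^N)=\tr\theta(w'^N)$ for every $\theta\in\Theta$, then the words $w$ and $w'$ are cyclically equivalent.
\end{theorem}

\begin{pf}
We include in $\Theta$ the one-dimensional representation that sends each letter to its own variable. It ensures that each letter occurs equally often in $w$ and $w'$.

Fix $a\in S$, take $(\lambda,\mu,v)$ from Proposition \ref{p:double}, and let $\nu=v\lambda$. The matrix $\nu$ commutes with $\mu(r)$ for every $r\in L$. Let $z$ be a word with $n\geq1$ occurrences of $a$, indexed in order by $\Z/n$. Write $au_i$ for the cyclic permutation of $z$ that begins at the $i$-th occurrence, and put
\[
c_z(i)=\lambda\mu(u_i)v=\tr\big(\nu\mu(u_i)\big).
\]
Thus $c_z(i)$ is the trace of the product obtained from $\mu(z)$ by replacing the $i$-th factor $\mu(a)$ with $\nu$. We shall read off the correlations of $c_z$ from traces.

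For $1\leq j\leq 6$, take new variables $x_j$ and $\varepsilon_j$. Put $\pi_j(s)=\mu(s)\otimes I_2$ for $s\neq a$, and
\begin{align*}
\pi_j(a)&=\mu(a)\otimes\diag(1,x_j)+\varepsilon_j\,\nu\otimes E_{21},\\
\pi_j^*&=\mu(a)\otimes x_jE_{12}+\varepsilon_j\,\nu\otimes E_{11}.
\end{align*}
We claim that the coefficient of $\varepsilon_j$ in $\tr(\pi_j^*\pi_j(u_i))$ is
\[
\sum_{d=0}^{n-1}c_z(i+d)\,x_j^d.
\]
If $\varepsilon_j$ is taken from $\pi_j^*$, the first tensor factor contributes $c_z(i)$ and the second contributes $1$. If it is taken from the $d$-th occurrence of $a$ in $u_i$, the first factor contributes $c_z(i+d)$ and the second contributes
\[
\tr\big(x_jE_{12}\diag(1,x_j)^{d-1}E_{21}\diag(1,x_j)^{n-1-d}\big)=x_j^d.
\]
This proves the claim.

For $1\leq k\leq6$, define
\[
\theta_{a,k}(s)=\bigotimes_{j=1}^k\pi_j(s)\quad(s\neq a),\qquad
\theta_{a,k}(a)=\bigotimes_{j=1}^k\pi_j(a)+\varepsilon_0\bigotimes_{j=1}^k\pi_j^*.
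\]
Both $\pi_j(a)$ and $\pi_j^*$ commute with $\pi_j(r)$ for $r\in L$, so $\theta_{a,k}$ is a representation of $S$. By the claim, the coefficient of $\varepsilon_0\varepsilon_1\cdots\varepsilon_k$ in $\tr\theta_{a,k}(z)$ is
\[
\sum_{0\leq d_1,\ldots,d_k<n}\Big(\sum_{i\in\Z/n}\prod_{j=1}^k c_z(i+d_j)\Big)x_1^{d_1}\cdots x_k^{d_k}.
\]
We include all the representations $\theta_{a,k}$ in $\Theta$.

Now let $w$ and $w'$ be as in the statement, and let $a$ be a letter that occurs in them. The functions $c_{w^N}$ and $c_{w'^N}$ have the same domain and the same correlations of order at most $6$. By Theorem \ref{t:six}, they have a value in common. So, after cyclically permuting $w$ and $w'$, we have $w^N=au$ and $w'^N=au'$ with $\lambda\mu(u)v=\lambda\mu(u')v$. By Proposition \ref{p:double} and Lemma \ref{l:recover}, the words $w_a$ and $w'_a$ are cyclically equivalent.

Up to swaps, $w$ is the product of the words $w_a$, one for each component, and likewise for $w'$. Letters from different components commute, so a rotation of one factor can be performed by swaps and a rotation of the whole product. Hence $w$ and $w'$ are cyclically equivalent.
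\end{pf}

\section{Proof of trace separability for special groups}\label{s:special}

For $S$ as in Section \ref{s:words}, the right-angled Coxeter group $W(S)$ is generated by $S$, subject to the relations $s^2=1$ for all $s$, and $rs=sr$ whenever $r$ and $s$ are adjacent. We call a word $w$ \emph{cyclically reduced} if, between any two occurrences of a letter $s$ in a power of $w$, there is a letter of $D(s)-\{s\}$.

Our first task is to recover the traces in Theorem \ref{t:words} from characters of $W(S)$. The representation that we use keeps track of descent sets, in the manner of the $W$-graph representations of Kazhdan and Lusztig \cite{KL}.

\begin{lemma}\label{l:coxeter}
There is a finite subset of $\X(W(S))$ with the following property. If its members agree on the elements represented by two cyclically reduced words, then these words are cyclically equivalent.
\end{lemma}

\begin{pf}
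Consider row vectors with basis $e_\sigma$, indexed by the subsets $\sigma\subseteq S$. For $s\in S$, define matrices $J_s$ and $C_s$ by
\[
e_\sigma J_s=\begin{cases}-e_\sigma& s\in\sigma,\\ e_\sigma& s\notin\sigma,\end{cases}
\qquad
e_\sigma C_s=\begin{cases}0& s\in\sigma,\\ e_{(\sigma-D(s))\cup\{s\}}& s\notin\sigma.\end{cases}
\]
Then $J_s^2=I$, $C_s^2=0$ and $J_sC_s=C_s=-C_sJ_s$. If $r$ and $s$ are adjacent, then $C_s$ does not affect whether $r\in\sigma$, and vice versa. It follows that $J_r$ and $C_r$ commute with $J_s$ and $C_s$. Hence, for any representation $\theta$ of $S$ and a new variable $t$, the formula
\[
\rho_\theta(s)=I\otimes J_s+t\,\theta(s)\otimes C_s
\]
defines a representation of $W(S)$. At $t=0$ its image is finite, so it is a family.

For a word $w=s_1\cdots s_\ell$, put $C_w=C_{s_1}\cdots C_{s_\ell}$. The polynomial $\tr\rho_\theta(w)$ has degree at most $\ell$ in $t$, and the coefficient of $t^\ell$ is $\tr\theta(w)\tr C_w$.

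We claim that $\tr C_w>0$ if $w$ is cyclically reduced. For any word $u$, let $\sigma(u)$ be the set of letters $s$ that occur in $u$, and whose last occurrence is followed by no letter of $D(s)$. Then $\sigma(us)=(\sigma(u)-D(s))\cup\{s\}$. If $us$ is a prefix of a power of $w$, then $s\notin\sigma(u)$, and so $e_{\sigma(u)}C_s=e_{\sigma(us)}$. Therefore
\[
e_{\sigma(w)}C_w=e_{\sigma(ww)}=e_{\sigma(w)}.
\]
The entries of $C_w$ are non-negative, so the claim follows.

Take the functions $g\mapsto\tr\rho_\theta(g^N)$, where $\theta$ either belongs to $\Theta$ or is the one-dimensional representation sending every letter to $1$. Suppose that they agree on cyclically reduced words $w$ and $w'$. The words $w^N$ and $w'^N$ are also cyclically reduced. The last choice of $\theta$ shows that they have the same length and that $\tr C_{w^N}=\tr C_{w'^N}\neq0$. The other choices then give $\tr\theta(w^N)=\tr\theta(w'^N)$ for all $\theta\in\Theta$, and Theorem \ref{t:words} applies.
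\end{pf}

A conjugacy class of $W(S)$ may split into several classes in a subgroup of finite index. To tell these apart, we label each letter by the corresponding hyperplane of a finite cover, as in \cite{HW}. The choice of a cover that is compatible with all the standard retractions follows Minasyan \cite{Mi}.

\begin{proposition}\label{p:cover}
Every finite-index subgroup $H$ of $W=W(S)$ contains a trace separable subgroup $K$ that is normal and of finite index in $W$.
\end{proposition}

\begin{pf}
Let $H_0\subseteq H\cap[W,W]$ be a normal subgroup of finite index in $W$. For $T\subseteq S$, let $r_T:W\to W$ be the retraction that fixes $T$ and kills $S-T$. Then $r_Tr_{T'}=r_{T\cap T'}$. Put
\[
K=\bigcap_{T\subseteq S}r_T^{-1}(H_0).
\]
This is a normal subgroup of finite index, it is contained in $H_0$, and $r_T(K)\subseteq K$ for every $T$. So the maps $r_T$ descend to $Q=W/K$. The image $Q_T$ of $\langle T\rangle$ in $Q$ is the set of fixed points of $r_T$, and hence
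\begin{equation}\label{e:intersect}
Q_T\cap Q_{T'}=Q_{T\cap T'}.
\end{equation}
Let $\st(s)$ consist of $s$ and the letters adjacent to it, and write $Q(s)=Q_{\st(s)}$. Every element of $Q(s)$ commutes with the image of $s$.

Let $\tilde S$ be the set of pairs $(s,qQ(s))$ with $s\in S$ and $q\in Q$. Two pairs are declared adjacent if their first coordinates are adjacent. For $\gamma\in W$ and a word $w=s_1\cdots s_\ell$ in $S$, define the \emph{lift} $w[\gamma]$ to be the word in $\tilde S$ whose $j$-th letter is
\[
\big(s_j,\ \gamma s_1\cdots s_{j-1}Q(s_j)\big).
\]
Here elements of $W$ stand for their images in $Q$. Since $s\in Q(s)$, inserting $ss$ into $w$ inserts the square of a letter into $w[\gamma]$. Since $r\in Q(s)$ and $s\in Q(r)$ for adjacent $r$ and $s$, the swaps of $w$ correspond exactly to the swaps of $w[\gamma]$. So $w[\gamma]$ represents an element $\phi_\gamma(g)\in W(\tilde S)$ that depends only on $\gamma K$ and on the element $g$ represented by $w$. We have $\phi_\gamma(gh)=\phi_\gamma(g)\phi_{\gamma g}(h)$. Hence $\phi_1$ restricts to a homomorphism $\phi:K\to W(\tilde S)$. Moreover, if $g=\gamma w\gamma^{-1}\in K$, then $\phi(g)$ is conjugate to the element represented by $w[\gamma]$.

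Pull back along $\phi$ the finite subset of $\X(W(\tilde S))$ given by Lemma \ref{l:coxeter}. Suppose that the resulting functions agree on $g,h\in K$. Write
\[
g=\gamma w\gamma^{-1},\qquad h=\gamma'w'\gamma'^{-1},
\]
where $\gamma,\gamma'\in W$ and the words $w,w'$ are as short as possible.

The word $w$ is cyclically reduced. Indeed, each letter occurs in $w$ an even number of times, because $K\subseteq[W,W]$. Thus any two consecutive occurrences of a letter in a power of $w$ lie in a single cyclic permutation of $w$. If only commuting letters lay between them, they could be cancelled, contrary to minimality. It follows that $w[\gamma]$ is cyclically reduced, and the same holds for $w'[\gamma']$. By Lemma \ref{l:coxeter}, some sequence of swaps and rotations takes $w[\gamma]$ to $w'[\gamma']$.

We follow this sequence in $W$. Suppose that $g=\eta u\eta^{-1}$. A swap of $u[\eta]$ gives $u_1[\eta]$, where $u_1$ is obtained from $u$ by a swap. If $u=su_0$, then, because $u$ represents an element of $K$, rotating $u[\eta]$ gives $(u_0s)[\eta s]$. In both cases the new word and the new base point again express $g$. We conclude that there is an $\eta\in W$ with
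\[
g=\eta w'\eta^{-1}\qquad\text{and}\qquad w'[\eta]=w'[\gamma'].
\]

Write $w'=s_1\cdots s_\ell$, and let $\xi$ be the image of $\gamma'^{-1}\eta$ in $Q$. The equality of the two lifts says that
\[
(s_1\cdots s_{j-1})^{-1}\,\xi\,(s_1\cdots s_{j-1})\in Q(s_j)\qquad(1\leq j\leq\ell).
\]
So $\xi\in Q(s_1)$. Then $\xi$ commutes with $s_1$, so $\xi\in Q(s_2)$, and inductively $\xi\in Q(s_j)$ for every $j$. By (\ref{e:intersect}), $\xi$ is the image of an element $\beta$ of the subgroup generated by $\bigcap_j\st(s_j)$. This element commutes with $w'$. Therefore $\eta\beta^{-1}\gamma'^{-1}$ lies in $K$ and conjugates $h$ to $g$.
\end{pf}

Next we pass to finite extensions. For ordinary conjugacy separability, arguments of this kind appear in \cite{CZ} and \cite{CW}.

\begin{proposition}\label{p:extension}
Let $K$ be a trace separable normal subgroup of finite index $e$ in a group $\Gamma$. Suppose that any $g,h\in\Gamma$ with $gK=hK$ and $g^e=h^e$ are conjugate in $\Gamma$. Then $\Gamma$ is trace separable.
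\end{proposition}

\begin{pf}
By Lemma \ref{l:single}, some $\chi\in\X(K)$ is injective on the conjugacy classes of $K$. Fix a coset $c\in\Gamma/K$, and let $G$ be the preimage of $\langle c\rangle$ in $\Gamma$. For $0\leq j\leq e$, define $\alpha_j\in\X(G)$ by
\[
\alpha_j(g)=\big(\Ind_K^G\chi^j\big)(g^e),
\]
where $\chi^0$ is the trivial character. If $g\in c$, then powers of $g$ represent the cosets of $K$ in $G$, so $\alpha_j(g)=[G:K]\,\chi(g^e)^j$.

The indicator function $\mathbf 1_c$ lies in $\X(G)$, being a linear combination of characters of the cyclic group $G/K$. So $\X(\Gamma)$ contains the function $\beta_{c,j}=\Ind_G^\Gamma(\mathbf 1_c\,\alpha_j)$, which is given by
\[
\beta_{c,j}(g)=\sum_{\substack{\gamma K\in\Gamma/K\\ \gamma g\gamma^{-1}\in c}}\chi(\gamma g^e\gamma^{-1})^j.
\]
By Newton's identities, the values $\beta_{c,0}(g),\ldots,\beta_{c,e}(g)$ determine the multiset of the values $\chi(\gamma g^e\gamma^{-1})$ that appear in this sum.

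Suppose that all the $\beta_{c,j}$ agree on $g$ and $h$, and take $c=hK$. The multiset for $h$ contains $\chi(h^e)$. So there is a $\gamma\in\Gamma$ with $\gamma g\gamma^{-1}\in hK$ and $\chi(\gamma g^e\gamma^{-1})=\chi(h^e)$. After multiplying $\gamma$ on the left by an element of $K$, we have $\gamma g^e\gamma^{-1}=h^e$, and still $\gamma g\gamma^{-1}\in hK$. By hypothesis, $\gamma g\gamma^{-1}$ is conjugate to $h$.
\end{pf}

To finish, we need the following results from the literature.

\begin{theorem}\label{t:known}
\leavevmode
\begin{enumerate}
\item {\rm(Haglund--Wise \cite{HW})} A special group is a retract of a finite-index subgroup of a finitely generated right-angled Artin group. Finite-index subgroups of special groups are special.
\item {\rm(Davis--Januszkiewicz \cite{DJ})} A finitely generated right-angled Artin group is a finite-index subgroup of some $W(S)$.
\item {\rm(Duchamp--Krob \cite{DK})} Right-angled Artin groups are residually torsion-free nilpotent. In particular, they have unique roots.
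\item {\rm(Minasyan--Zalesskii \cite{MZ})} Virtually special word-hyperbolic groups are conjugacy separable.
\item {\rm(Agol \cite{Ag}, Wise \cite{Wi})} The fundamental group of a hyperbolic $3$-manifold of finite volume is virtually special.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:main}
A virtually special group that has unique roots, or is word-hyperbolic, is trace separable.
\end{theorem}

\begin{pf}
We first show that special groups are trace separable. By parts (1)--(3) of Theorem \ref{t:known}, a special group is a retract of a group $H$ that has unique roots and has finite index in some $W(S)$. By Propositions \ref{p:cover} and \ref{p:extension}, $H$ is trace separable. Elements of a retract that are conjugate in $H$ are already conjugate in the retract. So restriction of characters proves the claim.

Now let $\Gamma$ be as in the statement. It has a special normal subgroup $K$ of finite index $e$. This subgroup is torsion-free and trace separable, and these properties persist if we replace it by a smaller normal subgroup of finite index. We must verify the hypothesis of Proposition \ref{p:extension}.

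\bigskip

\noindent
{\it Case 1.} $\Gamma$ has unique roots

\medskip

Here $g^e=h^e$ already implies that $g=h$.

\bigskip

\noindent
{\it Case 2.} $\Gamma$ is word-hyperbolic

\medskip

There are only finitely many conjugacy classes of elements of finite order in $\Gamma$. By part (4) of Theorem \ref{t:known}, we may choose $K$ so that these classes remain distinct in $\Gamma/K$. Suppose that $gK=hK$ and $g^e=h^e$. If $g$ has finite order, then so does $h$, and they are conjugate by the choice of $K$.

Otherwise, $z=g^e$ is a non-trivial element of the torsion-free hyperbolic group $K$, so its centralizer $C_K(z)$ is infinite cyclic. Conjugation by $g$ preserves $C_K(z)$ and fixes $z$, so it fixes $C_K(z)$ pointwise. The element $k=g^{-1}h$ lies in $C_K(z)$, and hence commutes with $g$. Then $h^e=g^ek^e$, so $k^e=1$. Therefore $k=1$ and $g=h$.
\end{pf}

\begin{pfof}{Theorems \ref{t:special}, \ref{t:3mfd} and \ref{t:effective}}
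Let $\Gamma$ be the fundamental group of an orientable hyperbolic $3$-manifold of finite volume. It is virtually special by part (5) of Theorem \ref{t:known}, and it is a torsion-free subgroup of $\PSL_2(\C)$. If $g^e=h^e\neq1$, then $g$ and $h$ lie in the centralizer of an element of infinite order in $\PSL_2(\C)$, which is abelian. So $(g^{-1}h)^e=1$ and $g=h$. Thus $\Gamma$ has unique roots, and Theorem \ref{t:3mfd} is a case of Theorem \ref{t:special}.

For any group as in Theorem \ref{t:special}, Theorem \ref{t:main} and Lemma \ref{l:single} provide a family in $\SL_d(R)$ whose character is injective on conjugacy classes. For free groups, Section \ref{s:free} provides such a family with $d=12$. Proposition \ref{p:reduce} now gives both the separating representation and the finite quotients.
\end{pfof}

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, The virtual Haken conjecture (with an appendix by I. Agol, D. Groves and J. Manning), \emph{Doc. Math.} 18 (2013), 1045--1087.

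\bibitem{CZ} S. C. Chagas and P. A. Zalesskii, Bianchi groups are conjugacy separable, \emph{J. Pure Appl. Algebra} 214 (2010), 1696--1700.

\bibitem{CW} O. Cotton-Barratt and H. Wilton, Conjugacy separability of 1-acylindrical graphs of free groups, \emph{Math. Z.} 272 (2012), 1103--1114.

\bibitem{DJ} M. W. Davis and T. Januszkiewicz, Right-angled Artin groups are commensurable with right-angled Coxeter groups, \emph{J. Pure Appl. Algebra} 153 (2000), 229--235.

\bibitem{DFP} J. Der\'e, M. Ferov and M. Pengitore, Survey on effective separability, preprint, 2022.

\bibitem{DT} S. Douba and K. Tsouvalas, Matrix entries, unipotents, and linearity of amalgams, arXiv:2603.23969.

\bibitem{DK} G. Duchamp and D. Krob, The lower central series of the free partially commutative group, \emph{Semigroup Forum} 45 (1992), 385--394.

\bibitem{GM} F. A. Gr\"unbaum and C. C. Moore, The use of higher-order invariants in the determination of generalized Patterson cyclotomic sets, \emph{Acta Cryst. Sect. A} 51 (1995), 310--323.

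\bibitem{HW} F. Haglund and D. T. Wise, Special cube complexes, \emph{Geom. Funct. Anal.} 17 (2008), 1551--1620.

\bibitem{HWZ} E. Hamilton, H. Wilton and P. A. Zalesskii, Separability of double cosets and conjugacy classes in 3-manifold groups, \emph{J. Lond. Math. Soc. (2)} 87 (2013), 269--288.

\bibitem{Ho} R. D. Horowitz, Characters of free groups represented in the two-dimensional special linear group, \emph{Comm. Pure Appl. Math.} 25 (1972), 635--649.

\bibitem{KL} D. Kazhdan and G. Lusztig, Representations of Coxeter groups and Hecke algebras, \emph{Invent. Math.} 53 (1979), 165--184.

\bibitem{LLM} S. Lawton, L. Louder and D. B. McReynolds, Decision problems, complexity, traces, and representations, \emph{Groups Geom. Dyn.} 11 (2017), 165--188.

\bibitem{Mi} A. Minasyan, Hereditary conjugacy separability of right angled Artin groups and its applications, \emph{Groups Geom. Dyn.} 6 (2012), 335--388.

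\bibitem{MZ} A. Minasyan and P. Zalesskii, Virtually compact special hyperbolic groups are conjugacy separable, \emph{Comment. Math. Helv.} 91 (2016), 609--627.

\bibitem{NR} S. Narayanan and M. Ren, Circular trace reconstruction, \emph{12th Innovations in Theoretical Computer Science Conference}, 2021.

\bibitem{Pe} L. Pebody, The reconstructibility of finite abelian groups, \emph{Combin. Probab. Comput.} 13 (2004), 867--892.

\bibitem{Ra} B. Randol, The length spectrum of a Riemann surface is always of unbounded multiplicity, \emph{Proc. Amer. Math. Soc.} 78 (1980), 455--456.

\bibitem{Sh} P. B. Shalen, Linear representations of certain amalgamated products, \emph{J. Pure Appl. Algebra} 15 (1979), 187--197.

\bibitem{We} B. A. F. Wehrfritz, Conjugacy separating representations of free groups, \emph{Proc. Amer. Math. Soc.} 40 (1973), 52--56.

\bibitem{Wi} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies 209, Princeton University Press, 2021.

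\bibitem{Wi2} D. T. Wise, Linearity of graph manifold groups, arXiv:2610.13801.

\bibitem{WY} X. Wu and S. Ye, 3-manifold groups are linear, arXiv:2610.17608.

\end{thebibliography}

\end{document}
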